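\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\pr{{\rm pr}}
\def\loc{{\rm loc}}
\def\dist{{\rm dist}}

\title[Strong scarring for contact metric structures]{Strong scarring for contact metric structures with Anosov Reeb flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
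We prove that any closed contact three-manifold with Anosov Reeb flow carries a smooth associated metric for which every invariant probability measure is a quantum limit of every eigenbasis of the subLaplacian. In particular, each closed Reeb orbit carries the whole mass of a sequence of eigenfunctions. Quantum Ergodicity holds for these operators, but the analogues of Quantum Unique Ergodicity, of Anantharaman's entropy bound and of the full support theorem of Dyatlov and Jin all fail. On the unit tangent bundle of a hyperbolic surface, it is enough to modify the Sasaki metric in an arbitrarily small ball. The proof uses Arnold diffusion towards the characteristic manifold to produce stable subRiemannian geodesics that spend almost all of their time near a given unstable Reeb orbit.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}

A Quantum Ergodicity (QE) theorem describes a density-one sequence of eigenfunctions and leaves the remaining ones unconstrained. For the Laplacian of a closed manifold of negative curvature, QE is due to \cite{Sch,Zel,CdV85}, and the Quantum Unique Ergodicity conjecture \cite{RS} predicts that there is no exceptional sequence. Hyperbolicity is known to limit the concentration of such a sequence: its limit measures have positive entropy \cite{An} and, on surfaces, full support \cite{DJ,DJN}. Thus eigenfunctions cannot concentrate on a closed geodesic, a phenomenon called \emph{strong scarring}. Partial scarring occurs for quantum cat maps \cite{FNDB}, and on hyperbolic manifolds all invariant measures are reached if eigenfunctions are replaced by quasimodes of logarithmic width \cite{ES}.

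For subLaplacians on contact manifolds, the relevant dynamics is the Reeb flow. In dimension three, Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT18} proved QE when this flow is ergodic, and showed that the part of a limit measure carried by the characteristic manifold is always Reeb invariant. Benedetto \cite{Ben} extended QE to contact metric structures of any dimension. Arnaiz and Rivi\`ere \cite{AR} refined the invariance property on unit tangent bundles of surfaces, and raised the question of the regularity of the limit measures in negative curvature. To our knowledge, nothing was known about the exceptional sequences when the Reeb flow is Anosov.

\vspace{0.25cm}

We show that the analogy with the elliptic theory breaks down at this point: no constraint other than invariance holds in general. Let $(M,\eta)$ be a closed connected contact manifold of dimension three, with contact distribution $\cD=\ker\eta$, Reeb vector field $R$ and Reeb flow $\Phi_t$. An \emph{associated metric} is determined by its restriction $g$ to $\cD$, which can be any smooth metric with area form $|d\eta|$. We write $g^*$ for the cometric on $T^*M$, $\nu$ for the normalized contact volume, and $-\Delta_g$ for the self-adjoint operator on $L^2(M,\nu)$ defined by the quadratic form
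\[
Q_g(\psi)=\int_M g^*(d\psi,d\bar\psi)\,d\nu .
\]
This is the subLaplacian studied in \cite{Ben}. It has discrete spectrum $\lambda_0\leq\lambda_1\leq\dots\to+\infty$. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume that the Reeb flow of $(M,\eta)$ is Anosov. There exists a smooth associated metric $g$ with the following property. For any orthonormal basis $(\varphi_k)_{k\in\N}$ of eigenfunctions of $-\Delta_g$ and any probability measure $m$ invariant by the Reeb flow, there is a sequence $k_j\to+\infty$ such that
\[
\int_M a\,|\varphi_{k_j}|^2\,d\nu\underset{j\to+\infty}{\longrightarrow}\int_M a\,dm
\]
for any continuous function $a$ on $M$.
\end{theorem}

Anosov Reeb flows are ergodic, so a density-one sequence of the same eigenfunctions converges to $\nu$. Taking for $m$ the measure on a closed orbit gives strong scarring, with zero entropy and one-dimensional support. Also, $\inf_k\|\varphi_k\|_{L^2(U)}=0$ for any open set $U$ whose closure misses a closed orbit.

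The metric can be localized. We call an associated metric $g_0$ \emph{symmetric along} a closed Reeb orbit $\gamma_0$ if a neighborhood of $\gamma_0$ carries a free circle action which preserves $\eta$ and $g_0$ and has $\gamma_0$ as an orbit. Such pairs always exist (Lemma~\ref{lem:symmetric}), so Theorem~\ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:local}
Assume that the Reeb flow is Anosov and that $g_0$ is symmetric along a closed orbit. Let $O\subset M$ be any nonempty open set. Then the conclusion of Theorem~\ref{thm:main} holds for smooth associated metrics $g$ that are equal to $g_0$ outside $O$ and arbitrarily close to $g_0$ in the $C^1$ topology.
\end{theorem}

The main example is the unit tangent bundle of a closed oriented hyperbolic surface, where the Reeb flow is the geodesic flow. The Sasaki metric is symmetric along every closed orbit, the action being induced by the translations along the corresponding geodesic.

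\begin{remark}\label{rem:microlocal}
The sequences that we construct concentrate microlocally on the characteristic manifold $\Sigma=\cD^\perp\setminus 0$. For a real eigenbasis, the microlocal limits carried by $\Sigma$ are therefore exactly the even lifts of the invariant probability measures. This is a converse to \cite[Theorem B]{CHT18}. We make no claim about generic metrics, about the unperturbed Sasaki metric or about higher dimensions. We also do not know whether scarring can occur within a single Landau level.
\end{remark}

\subsection{Strategy of the proof}

SubRiemannian geodesics with large vertical momentum spiral around Reeb orbits \cite{Mel,CHT21}, and inherit their instability. The vertical momentum is an adiabatic invariant, but it is not conserved over very long times. We use this to bring geodesics back to a region where the instability can be undone.

Near $\gamma_0$, the symmetry provides invariant tori $T_c$ of the geodesic flow, indexed by a large momentum $c$. After a small perturbation of the metric, any two of them are joined by a chain of heteroclinic orbits. This is the mechanism of Arnold \cite{Arn}, in the form used for Mather's acceleration problem in \cite{BT,DLS}. The genericity argument is a parameter count in the spirit of \cite{GT}. A second perturbation, the only one that is not small in $C^\infty$, makes the unstable manifold of one torus coincide with the stable manifold of another on an open set.

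Now let $\gamma$ be a closed Reeb orbit. We connect the tori to a hyperbolic closed geodesic $\sigma$ spiraling around $\gamma$. Consider a geodesic that turns many times around $\sigma$, descends the chain, crosses the tangency and climbs back. At the tangency, the directions that have been expanded are sent to those about to be contracted. A small correction then closes this geodesic and makes it linearly stable, as in \cite{New,GST}. It spends almost all of its time near $\gamma$.

A stable closed geodesic carries Gaussian beams \cite{Ral}. We turn them into eigenfunctions by varying the metric, following the idea of Hassell \cite{Has} and its application to elliptic geodesics of surfaces by Colin de Verdi\`ere \cite{CdV09}. Here the volume is fixed and the perturbation must be supported in a small ball, so we compare the speed of the quasi-eigenvalue with the speeds of the eigenvalues. The tangency survives all these steps, and a Baire argument treats a dense family of closed Reeb orbits at once.

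\subsection{Organization of the paper}

Section~\ref{sect:geodesics} contains a perturbation lemma for associated metrics. In Section~\ref{sect:spiral}, we describe the geodesic flow near $\Sigma$ and construct the tori. The chains and the tangency are obtained in Section~\ref{sect:diffusion}, and the stable geodesics in Section~\ref{sect:stable}. Section~\ref{sect:eigen} deals with eigenfunctions and ends with the proof of Theorem~\ref{thm:local}. The Gaussian beams are constructed in Appendix~\ref{sect:beams}.

\section{Geodesics of contact metric structures}
\label{sect:geodesics}

We denote by $\cG$ the space of associated metrics with the $C^\infty$ topology, which is completely metrizable. Unless stated otherwise, smallness refers to this topology. If $A$ is a field of $g$-symmetric trace-free endomorphisms of $\cD^*$, then $g^*(e^A\cdot,\cdot)$ is the cometric of an associated metric, denoted by $g_A$.

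\subsection{Generalities}

Let $\cE=\{g^*=1\}\subset T^*M$, with projection $\pr:\cE\to M$ and Liouville form $\Theta$. The geodesic flow is the Hamiltonian flow of $\frac12g^*$ on $\cE$, and it is the Reeb flow of $\Theta$. By a \emph{geodesic} we mean an orbit $\sigma$ in $\cE$. Its \emph{trace} is its projection to $M$, and $\bar\sigma(t)=-\sigma(-t)$ is its reverse. A \emph{section} is a hypersurface of $\cE$ transverse to the flow. It is symplectic of dimension four.

Closed geodesics and closed Reeb orbits are always travelled once. We write $m_\sigma$ and $m_\gamma$ for the probability measures on $M$ given by their time averages.

\begin{definition}
A closed geodesic, or its linearized Poincar\'e map, is \emph{stable} if the eigenvalues of this map are $e^{\pm i\theta_1},e^{\pm i\theta_2}$ with $\theta_1,\theta_2$ real and
\[
j_1\theta_1+j_2\theta_2\notin2\pi\Z\qquad\text{for } j\in\Z^2,\quad 0<|j_1|+|j_2|\leq21 .
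\]
\end{definition}

Stability is an open condition on the symplectic group. Let $(X,Y)$ be a local orthonormal frame of $\cD$ with $d\eta(X,Y)=-1$. In the coordinates $p(X)=\cos\vartheta$, $p(Y)=\sin\vartheta$, $p_R=p(R)$ on $\cE$, the generator of the geodesic flow has the form
\begin{equation}\label{eq:generator}
G=\cos\vartheta\,X+\sin\vartheta\,Y+\big(p_R+a(q,\vartheta)\big)\partial_\vartheta+b(q,\vartheta)\,\partial_{p_R}.
\end{equation}

\begin{lemma}\label{lem:crossing}
The trace of a geodesic $\sigma$ meets the trace of a geodesic other than $\sigma$ and $\bar\sigma$ at countably many times. All but countably many of its points are \emph{simple}, that is, visited only once (once per period if $\sigma$ is closed).
\end{lemma}

\begin{proof}
By \eqref{eq:generator}, the $2$-jet of the trace at a point determines the geodesic. Two compact regular arcs with infinitely many crossings have a contact of order two at some point. They then come from equal or reverse geodesics. For self-crossings, it remains to note that $\sigma(t')=-\sigma(t)$ is impossible, since the covector would vanish at time $(t+t')/2$.
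\end{proof}

Let $W$ be the four-dimensional symplectic space of solutions $\xi(t)\in T_{\sigma(t)}\cE$ of the linearized equation along $\sigma$, modulo $G$. We set $y_\xi(t)=\eta(d\pr\,\xi(t))$.

\begin{lemma}\label{lem:jacobi}
For any $t$, the map $\xi\mapsto(y_\xi,\dot y_\xi,\ddot y_\xi,\dddot y_\xi)(t)$ is an isomorphism from $W$ to $\R^4$. Moreover, $(y_\xi,\dot y_\xi)(t)$ are linear coordinates of $d\pr\,\xi(t)$ modulo the tangent line to the trace.
\end{lemma}

\begin{proof}
Let $V=-\sin\vartheta\,X+\cos\vartheta\,Y$. By \eqref{eq:generator}, the bracket with $G$ sends each vector of the list $(\partial_{p_R},\partial_\vartheta,V,R)$, except the last, to the next one, up to sign and modulo $G$ and the preceding vectors. Hence the forms $\mathcal L_G^j\eta$, $0\leq j\leq3$, which vanish on $G$, have an invertible triangular matrix on this list. The lemma follows from $y_\xi^{(j)}=(\mathcal L_G^j\eta)(\xi)$ and $\mathcal L_G\eta=d\eta(\dot q,\cdot)$.
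\end{proof}

\subsection{A perturbation lemma}

The next statement is a version for associated metrics of a classical result \cite{KT}. See \cite{AZ} for related subRiemannian results.

\begin{lemma}\label{lem:control}
Let $\sigma$ be a geodesic segment from $z_-$ to $z_+$, and let $\Pi_\pm$ be sections through $z_\pm$. Let $B$ be a small neighborhood of an interior point of the trace which the segment visits only once. There is a smooth finite-dimensional family of metrics $g^w$, with $g^0=g$ and $g^w=g$ outside $B$, whose transition maps $F_w:\Pi_-\to\Pi_+$ have the following property: the map $w\mapsto(F_w(z_-),dF_w(z_-))$ is a submersion at $0$ to the manifold of pairs made of a point and a symplectic linear map.

In particular, for any $(z,z',\mathsf K)$ close enough to $(z_-,z_+,dF_0(z_-))$, with $\mathsf K$ symplectic, there is a small $w$ such that $F_w(z)=z'$ and $dF_w(z)=\mathsf K$.
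\end{lemma}

\begin{proof}
Let $\mathsf S$ be a field of $g$-orthogonal reflections of $\cD^*$ on $B$ fixing $\sigma(t)|_{\cD}$ along the trace. For $v\in C_c^\infty(B)$, consider the metrics $g_{sv\mathsf S}$. The derivative of the cometric at $s=0$ is $v\,g^*(\mathsf Sp,p)$, and the second factor equals $1$ on $\sigma$. Let $I$ be a short interval of times spent in $B$.

Suppose that $v$ vanishes on the trace. By variation of constants, the symplectic product of $\xi\in W$ with the first variation of the endpoint is, up to a fixed factor, $\int dv(d\pr\,\xi)\,dt$. By Lemma~\ref{lem:jacobi}, this can be $\int(f_0y_\xi+f_1\dot y_\xi)\,dt$ with arbitrary $f_i\in C_c^\infty(I)$. These integrals all vanish only if $\xi=0$, so every variation of the endpoint occurs.

Suppose now that $v$ vanishes to second order on the trace. Then $\sigma$ is still a geodesic. The first variation of the linearized map is given by the Hamiltonian matrix of the quadratic form
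\[
\xi\mapsto\int\big(f_0y_\xi^2+f_1y_\xi\dot y_\xi+f_2\dot y_\xi^2\big)\,dt,
\]
with arbitrary $f_i\in C_c^\infty(I)$. We must show that every quadratic form on $W$ is obtained. Let $\sum_i\epsilon_i\,\xi_i\otimes\xi_i$ be a symmetric tensor annihilating all of them. Set $k(t,t')=\sum_i\epsilon_iy_{\xi_i}(t)y_{\xi_i}(t')$ and $k_{jl}(t)=\partial_t^j\partial_{t'}^lk(t,t)$. Then $k_{00}=k_{10}=k_{11}=0$ on $I$. Differentiating and using the symmetry of $k$, we get successively $k_{20}=0$, $k_{21}=0$ and $k_{30}=0$. By Lemma~\ref{lem:jacobi}, $k(\cdot,t')=0$ for every $t'\in I$. Since $\xi\mapsto y_\xi|_I$ is injective, the tensor is zero.

The last assertion follows from the implicit function theorem.
\end{proof}

\subsection{Symmetric metrics}

From now on, the Reeb flow is Anosov. It preserves $\nu$, so it is transitive. We will use that any two closed orbits are joined by heteroclinic orbits, and that the orbits homoclinic to a given closed orbit are dense.

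\begin{lemma}\label{lem:symmetric}
There is an associated metric which is symmetric along a closed Reeb orbit.
\end{lemma}

\begin{proof}
In a horseshoe on two symbols, the sign of the multipliers is multiplicative under concatenation of words. So there is a closed orbit $\gamma_0$ with positive multipliers. Let $\ell_0$ be its period. By the smooth Birkhoff normal form \cite{Ste,BLW}, its Poincar\'e map is conjugate, by an area-preserving germ, to $(x,y)\mapsto(e^{k'(xy)}x,e^{-k'(xy)}y)$ for a smooth function $k$, which we normalize by $k(0)=\ell_0$. This is the Poincar\'e map on $\{t=0\}$ of the contact form
\[
\eta_0=k(xy)\,dt+\tfrac12(x\,dy-y\,dx),\qquad t\in\R/\Z .
\]
The pullback of $\eta$ by the conjugacy differs from $\eta_0|_{t=0}$ by an exact form. Sliding the section of $M$ along the Reeb flow, we make them equal. A return map $P$ and its return time $\tau$ satisfy $P^*\eta-\eta=d\tau$, so the two return times agree as well. The conjugacy therefore extends along the flows to a diffeomorphism near $\gamma_0$ identifying $\eta$ with $\eta_0$. It remains to choose an associated metric independent of $t$ near $\gamma_0$ and to extend it to $M$.
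\end{proof}

\section{The geodesic flow near the characteristic manifold}
\label{sect:spiral}

We now fix $g_0$, $\gamma_0$ and $O$ as in Theorem~\ref{thm:local}. Let $N_0=\R/\Z\times{\rm disc}$ be a small invariant neighborhood of $\gamma_0$, with coordinates $(t,z)$, such that $\gamma_0=\{z=0\}$, the action is generated by $\partial_t$ and $k=\eta(\partial_t)>0$. Shrinking $O$ and $N_0$, we assume that their closures are disjoint. \emph{All metrics considered below are equal to $g_0$ outside $O$.}

The closed Reeb orbits and the orbits joining them form a countable family of curves. We can thus choose a section $X$ of $\cD$, invariant and nonzero near $\overline{N_0}$, which vanishes on none of them. On $N=\{X\neq0\}$, we complete it to a frame $(X,Y)$ of $\cD$ with $d\eta(X,Y)=-1$, also invariant near $\overline{N_0}$.

\subsection{The return map}

We need only the first step of the normal form of \cite{Mel,CHT18}.

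\begin{proposition}\label{prop:return}
There is a section $\Pi\subset\cE$ with coordinates $(q,\rho)$, where $q\in N$ and $\rho$ is large (locally uniformly in $q$), whose first return map $f$ satisfies the following.
\begin{itemize}
\item[(i)] $\Theta|_\Pi=\rho\eta$, and $f^*(\rho\eta)-\rho\eta$ is exact. The trace of the geodesic from $(q,\rho)$ to $f(q,\rho)$ stays within $O(1/\rho)$ of $q$.
\item[(ii)] For $\kappa$ large, in the coordinates $(q,r)$ with $r=\rho/\kappa$, $f$ is the time $\pi\kappa^{-2}$ map of a $\pi\kappa^{-2}$-periodic vector field $r^{-2}R+O(\kappa^{-1})$. Hence, if $\kappa\to+\infty$ and $n\pi\kappa^{-2}\to T$, then
\begin{equation}\label{eq:limit}
f^n\longrightarrow\big[(q,r)\mapsto(\Phi_{T/r^2}(q),r)\big]
\end{equation}
near any compact set whose trajectories remain in $N$. These estimates hold in $C^3$, uniformly for metrics close to $g$.
\item[(iii)] Over $N_0$, the map $f$ commutes with the circle action and preserves $c=\rho\,k$.
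\end{itemize}
\end{proposition}

\begin{proof}
Let $(X^*,Y^*,\eta)$ be the coframe dual to $(X,Y,R)$. Write the covectors near the positive half of $\Sigma$ as $\rho(\eta+uX^*+vY^*)$, and let $w=(u,v)$. The Liouville form is $\rho\Theta_1$, with $\Theta_1=\eta+uX^*+vY^*$. Set
\[
\Theta_0=\eta+\tfrac12(u\,dv-v\,du),\qquad\Psi(q,w)=(\exp(uY-vX)q,w).
\]
Since $d\eta=-X^*\wedge Y^*$, the form $\beta=\Psi^*\Theta_0-\Theta_1$ and its differential vanish along $\{w=0\}$. The radial homotopy formula gives $\beta=d\psi+\beta'$, where $\psi$ and $\beta'$ are $O(|w|^2)$. We apply Moser's method to $\Theta^s=\Theta_1+s\beta$ with the vector field $V_s-\psi R_s$, where $R_s$ is the Reeb field of $\Theta^s$ and $V_s\in\ker\Theta^s$ solves $\iota_{V_s}d\Theta^s=-\beta'$ on $\ker\Theta^s$. This gives a diffeomorphism ${\rm id}+O(|w|^2)$ pulling $\Psi^*\Theta_0$ back to $(1+O(|w|^2))\Theta_1$.

We obtain new coordinates, independent of $g$ and still denoted by $(q,\rho,w)$, in which the base point is $q+O(|w|)$, the Liouville form is $\rho\Theta_0$, and
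\[
g^*=\rho^2\big(h_q(w)+O(|w|^3)\big).
\]
Here $h_q$ is a positive quadratic form of determinant one. The construction commutes with the circle action near $\overline{N_0}$.

Write $w=|w|e^{i\theta}$ and solve $g^*=1$ for $|w|$. On $\cE$, we find
\[
\Theta=\rho\eta+I\,d\theta,\qquad I=\tfrac12\rho|w|^2=\frac1{2\rho\,h_q(e^{i\theta})}+\rho^{-2}I_1(q,\theta,\rho^{-1}),
\]
with $I_1$ smooth. The geodesics are the characteristics of $d\Theta$, so they are directed by $\partial_\theta+V$, where $\iota_Vd(\rho\eta)=d_{q,\rho}I$. We take $\Pi=\{\theta=0\}$. Then (i) holds, a primitive being the return time. Point (iii) expresses the conservation of the momentum $\Theta(\partial_t)$.

In the variables $(q,r)$ and the time $\theta/(2\kappa^2)$, the geodesics solve the Hamilton equations for the form $d(r\eta)$ and the Hamiltonian
\[
2\kappa I=\frac1{r\,h_q(e^{i\theta})}+O(\kappa^{-1}).
\]
The remainder is uniform in $\theta$, with any number of derivatives in $(q,r)$. As $\det h_q=1$, the mean of $1/h_q(e^{i\theta})$ is $1$. The Hamiltonian field of $1/r$ is $r^{-2}R$. The usual averaging change of variables ${\rm id}+O(\kappa^{-2})$, which is the identity for $\theta\in2\pi\Z$, now gives (ii).
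\end{proof}

\subsection{Invariant tori}
\label{subsect:tori}

The function $k$ is a first integral of the Reeb flow. It equals the period $\ell_0$ of $\gamma_0$ on the local weak stable and unstable manifolds $W^{s,u}_\loc(\gamma_0)$. Over $N_0$, we use the coordinates $(z,c,t)$ on $\Pi$. By (iii), the map $F=f^{\lfloor\kappa^2\rfloor}$ has the form
\begin{equation}\label{eq:skew}
F(z,c,t)=(P_c(z),c,t+\tau(z,c)).
\end{equation}
When $\kappa\to+\infty$ and $C=c/\kappa$ stays in a compact subset of $(0,+\infty)$, it converges to the Reeb flow at time $\pi k(z)^2/C^2$. For this limit, $z=0$ is a saddle point and $\tau(0,C)=\pi\ell_0/C^2$.

We apply the stable manifold theorem with parameters. For $c$ large, $P_c$ has a saddle point $z(c)$, and
\begin{equation}\label{eq:twist}
\frac{d}{dc}\,\tau(z(c),c)\neq0 .
\end{equation}
Let $T_c$ be the circle $\{z(c)\}\times\{c\}\times\R/\Z$. Let $W^{s,u}_\loc(T_c)$ be the products of the local stable and unstable curves of $z(c)$ with $\{c\}\times\R/\Z$. They consist of the points of momentum $c$ whose forward, respectively backward, orbit stays near $\gamma_0$. In particular, they are locally invariant by $f$ and do not depend on $\kappa$. They are Lagrangian, since they are tangent to $\partial_t$ and $\iota_{\partial_t}d\Theta=-dc$. In the coordinates $(q,r)$, as $\kappa\to+\infty$, the hypersurfaces $\cW^{s,u}=\bigcup_cW^{s,u}_\loc(T_c)$ satisfy
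\begin{equation}\label{eq:W}
\cW^{s,u}\longrightarrow W^{s,u}_\loc(\gamma_0)\times(0,+\infty)\quad\text{locally in }C^1 .
\end{equation}
These local objects depend only on $g_0$. We also write $T_c$ for the invariant two-torus of $\cE$ generated by the circle, and $W^{s,u}(T_c)\subset\cE$ for its global invariant manifolds.

\subsection{An inclination lemma}

We call \emph{saddle} either a torus $T_c$ or a hyperbolic closed geodesic. A \emph{connection} $S\to S'$ between saddles is a geodesic along which $W^u(S)$ and $W^s(S')$ meet transversally in $\cE$. For general results of the following type, see \cite{FM}.

\begin{lemma}\label{lem:inclination}
Let $S_0\to S_1\to\dots\to S_l$ be connections and let $z_*\in W^u(S_l)$. Then $W^u(S_0)$ contains discs converging in $C^1$ to a small neighborhood of $z_*$ in $W^u(S_l)$. We may require their backward orbits to stay in any given neighborhood of the union of the saddles, the connections and the backward orbit of $z_*$. The same holds for stable manifolds, with time reversed.
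\end{lemma}

\begin{proof}
By induction, it is enough to show that the iterates of a surface $L$, transverse in a section to the stable manifold of a saddle, contain discs converging in $C^1$ to the local unstable manifold, through orbits that stay near the saddle. For a closed geodesic, this is the classical inclination lemma \cite{PdM}.

For a torus $T_{c_*}$, we straighten the invariant curves of $P_c$ and write \eqref{eq:skew} as
\[
F(x,y,c,t)=(\alpha x,\beta y,c,t+\tau).
\]
Here $\alpha,\beta,\tau$ are smooth functions of $(x,y,c)$, and $|\alpha|^{-1},|\beta|\leq\mu<1$ on a small box. After some iterations, $L$ is a graph $(y,t)=(y_L,t_L)(x,c)$ near $(x,c)=(0,c_*)$. By the planar inclination lemma, for $n$ large and each $(x,c)$ in a fixed neighborhood of $(0,c_*)$, there is a unique orbit $(x_j,y_j,c,t_j)_{0\leq j\leq n}$ in the box starting on $L$ with $x_n=x$.

We have $|x_j|\leq\eps\mu^{n-j}$ and $|y_j|\leq\eps\mu^j$, where $\eps$ is the size of the box. Let $\partial$ be $\partial_x$ or $\partial_c$, and let $D=\max_j(|\partial x_j|+|\partial y_j|)$. Differentiating the recursion gives
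\[
|\partial x_j|\leq\mu|\partial x_{j+1}|+C(1+D)|x_j|,\qquad|\partial y_{j+1}|\leq\mu|\partial y_j|+C(1+D)|y_j| ,
\]
with $|\partial x_n|\leq1$ and $|\partial y_0|\leq C_L(1+|\partial x_0|)$. For $\eps$ small and $n$ large, these inequalities first show that $D$ is bounded. They then give $|\partial x_j|=O(\mu_1^{n-j})$ and $|\partial y_j|=O(\mu_1^j)$ for any $\mu_1\in(\mu,1)$. Hence, as functions of $(x,c)$ and in $C^1$,
\[
y_n\to0,\qquad t_n=t_L(x_0,c)+\sum_{j<n}\tau(x_j,y_j,c)=n\,\tau(0,0,c)+O(1).
\]
By \eqref{eq:twist}, the equation $t_n(x,c)=t+\lfloor n\tau(0,0,c_*)\rfloor$ has a solution $c(x,t)=c_*+O(1/n)$ in $C^1$, for bounded $t$. Thus $F^n(L)$ contains graphs over $(x,t)$ converging in $C^1$ to $\{y=0,\ c=c_*\}$.
\end{proof}

\section{Diffusion and tangency}
\label{sect:diffusion}

Let $\gamma_1$ and $\gamma_2$ be two distinct Reeb orbits homoclinic to $\gamma_0$ and passing through $O$. We fix an open neighborhood $N_1$ of the compact set $\overline{N_0}\cup\gamma_1$ such that $\gamma_2$ meets $O\setminus\overline{N_1}$.

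\subsection{Chains of tori}

We first connect all the tori along $\gamma_1$.

\begin{proposition}\label{prop:chains}
There are a metric $g_1$, arbitrarily close to $g_0$, and a number $c_1$ such that, for any $c,c'>c_1$, there is a finite chain of connections between tori leading from $T_c$ to $T_{c'}$, with all traces in $N_1$.
\end{proposition}

\begin{proof}
Let $B_1\subset O$ be a closed ball whose interior meets $\gamma_1$. We work in a small neighborhood $\mathcal U$ of $g_0$ in the complete space of metrics equal to $g_0$ outside $B_1$. Proposition~\ref{prop:return} is uniform on $\mathcal U$.

\emph{Step 1: annuli of heteroclinic geodesics.} Choose $q_1\in\gamma_1\cap W^u_\loc(\gamma_0)$ and $T>0$ such that $\Phi_T(q_1)\in W^s_\loc(\gamma_0)$. Let $\kappa$ be a large integer and $n=\lfloor T\kappa^2/\pi\rfloor$. The weak stable and unstable manifolds of $\gamma_0$ are transverse. By \eqref{eq:limit} and \eqref{eq:W}, on a fixed neighborhood of $(q,r)=(q_1,1)$, the intersection
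\[
\Gamma=\cW^u\cap f^{-n}(\cW^s)
\]
is therefore transverse, and it is a surface $C^1$-close to a piece of $\gamma_1\times(0,+\infty)$. It has coordinates $(t,r)$, and $d\Theta$ is an area form on it. Set $c^-=c$ and $c^+=c\circ f^n$ on $\Gamma$. The geodesic through a point of $\Gamma$ goes from $T_{c^-}$ to $T_{c^+}$, and its trace lies in $N_1$.

Both functions $c^\pm/\kappa$ are $C^1$-close to $\ell_0r$, so their level curves are graphs over $t$. If two curves $\{c^-=c\}$ and $\{c^+=c'\}$ cross transversally in $\Gamma$, they give a connection $T_c\to T_{c'}$. We let $c$ vary in $J_\kappa=\{|c/\kappa-\ell_0|\leq\eps\}$, with $\eps$ small and fixed. The interiors of these intervals cover a half-line $(c_1,+\infty)$.

The map $f$ leaves $\Gamma$ locally invariant, preserves $c^\pm$, and increases $t$ by an amount comparable to $\kappa^{-2}$. Gluing the two sides of a fundamental domain yields an annulus, in which the curves $\{c^\pm=c\}$ are essential circles.

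\emph{Step 2: the two circles $\{c^\pm=c\}$ cross or coincide.} Close an arc from $z$ to $f(z)$ by the geodesic segment joining these points, and call \emph{action} the integral of $\Theta$ on the resulting loop. The action is invariant by $f$. By Stokes' formula, the signed area between two essential circles is the difference of their actions.

For $\{c^-=c\}$, the loop lies in the Lagrangian $W^u(T_c)$, in its local part, which retracts onto the torus. It turns once in $\theta$ and, being short in $q$, does not turn in $t$. For $\{c^+=c\}$, after applying $f^n$, the same holds in $W^s(T_c)$. The two actions are thus equal to the integral of $\Theta$ on the same homology class of $T_c$, and the signed area between the circles is zero. If they are distinct, it follows that
\begin{equation}\label{eq:signs}
c^+-c\ \text{ changes sign on }\{c^-=c\},\qquad c^--c\ \text{ changes sign on }\{c^+=c\}.
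\end{equation}

\emph{Step 3: generically, they never coincide.} Let $e(c,t)$ be the value of $c^+-c^-$ at the point of $\{c^-=c\}$ with coordinate $t$. The set of metrics in $\mathcal U$ such that $e(c,\cdot)\not\equiv0$ for all $c\in J_\kappa$ is open. We prove that it is dense.

Given $c\in J_\kappa$, choose $t_1,t_2$ corresponding to two geodesics that are neither equal nor reverse. By Lemma~\ref{lem:crossing}, the first one has a simple point in the interior of $B_1$ which is not on the trace of the second. By Lemma~\ref{lem:control}, a perturbation near this point moves its image under $f^n$, to first order, in any direction. We choose a direction tangent to $\cW^s$ on which $dc\neq0$. This changes $e(c,t_1)$ to first order and leaves $e(c,t_2)$ fixed. The roles of $t_1$ and $t_2$ can be exchanged.

By compactness, we find finitely many intervals covering $J_\kappa$, a pair $(t_1,t_2)$ for each of them, and one family of metrics with small parameter $w\in\R^d$, such that $w\mapsto(e(c,t_1),e(c,t_2))$ is a submersion for $c$ in the corresponding interval. The zero set of this map in the variables $(c,w)$ has dimension $d-1$. Its projection to $\R^d$ is negligible, which proves the density.

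By Baire's theorem, there is $g_1\in\mathcal U$ for which \eqref{eq:signs} holds for all large $\kappa$ and all $c\in J_\kappa$.

\emph{Step 4: conclusion.} By \eqref{eq:signs} and continuity, any $c_*>c_1$ has a neighborhood $J$ such that, for each $c\in J$, the function $c^\pm$ takes all values in $J$ on the circle $\{c^\mp=c\}$. Let $c,c'\in J$. By Sard's theorem, almost every $c''\in J$ is a regular value of $c^+$ on $\{c^-=c\}$ and of $c^-$ on $\{c^+=c'\}$. Then $T_c\to T_{c''}\to T_{c'}$. The proposition follows from the connectedness of $(c_1,+\infty)$.
\end{proof}

\subsection{An open set of tangencies}

We now modify the metric along $\gamma_2$.

\begin{proposition}\label{prop:tangency}
There are a metric $g_2$, arbitrarily $C^1$-close to $g_1$ and equal to $g_1$ outside a compact subset of $O\setminus\overline{N_1}$, and numbers $c_\pm>c_1$, with the following property. A geodesic $\sigma_*$, whose trace meets $O\setminus\overline{N_1}$, goes from $T_{c_-}$ to $T_{c_+}$, and the branches of $W^u(T_{c_-})$ and $W^s(T_{c_+})$ through $\sigma_*$ coincide near each of its points.
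\end{proposition}

\begin{proof}
Step 1 above, applied to $\gamma_2$ and $g_1$, gives a geodesic $\sigma_*$ from some $T_{c_-}$ to some $T_{c_+}$ passing over $O\setminus\overline{N_1}$. Each of the two Lagrangian branches through $\sigma_*$ defines a plane in $W$. By Lemma~\ref{lem:jacobi}, the branch is a graph over $M$ near $\sigma_*(t)$ when the Wronskian of a basis $y_1,y_2$ of this plane does not vanish at $t$. The functions $y_1,y_2$ are not proportional on any interval, so this happens on a dense open set of times.

We can thus choose a short arc $\alpha$ of simple points in $O\setminus\overline{N_1}$, near which the two branches are the graphs of $dS^u$ and $dS^s$. Let $d$ be the distance to the trace of $\sigma_*$ near $\alpha$. Since $dS^u=dS^s$ on $\alpha$, we may assume that $S^s-S^u=O(d^2)$. Let $\chi$ be a smooth function equal to $0$ near the beginning of $\alpha$ and to $1$ near its end, and set
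\[
S=S^u+\chi\,(S^s-S^u),\qquad u=\log|\nabla S|,
\]
where the horizontal gradient and the norm are those of $g_1$. We have $|\nabla S^u|=|\nabla S^s|=1$, and $\nabla S^u$ is tangent to $\alpha$. Hence $u=O(d^2)$, and $u=0$ near both ends of $\alpha$.

Let $(V,V^\perp)$ be the orthonormal frame with $V=\nabla S/|\nabla S|$. Let $\psi$ be a cutoff at scale $\eps$, equal to $1$ near $\alpha$ and supported in $\{d<\eps\}$. We define, in the tube around $\alpha$,
\[
g_2^*=e^{-2\psi u}\,V\otimes V+e^{2\psi u}\,V^\perp\otimes V^\perp,
\]
and $g_2=g_1$ elsewhere. This metric is associated, and $\|g_2-g_1\|_{C^1}=O(\eps)$. As $g_2-g_1=O(d^2)$, $\sigma_*$ is still a geodesic. Near $\alpha$ we have $g_2^*(dS,dS)=1$, so the graph of $dS$ is invariant by the new flow. It agrees with the unstable branch at the beginning of $\alpha$ and with the stable branch at its end. For $\eps$ small, the rest of $\sigma_*$ stays away from the modification, and the result follows.
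\end{proof}

\section{Stable geodesics near closed Reeb orbits}
\label{sect:stable}

Let $K$ be the union of $\overline{N_1}$ and the trace of $\sigma_*$. It is compact, and $O'=O\setminus K$ is open and nonempty. We denote by $\cX_0$ the set of metrics equal to $g_2$ outside some compact subset of $O'$, and by $\cX$ its closure in $\cG$.

Any $g\in\cX_0$ equals $g_2$ on a neighborhood of $K$. So the chains of Proposition~\ref{prop:chains} exist for $g$. Moreover, the geodesics of $W^u(T_{c_-})$ close enough to $\sigma_*$ have the tangency property of Proposition~\ref{prop:tangency}. By Lemma~\ref{lem:crossing}, those distinct from $\sigma_*$ pass over $O'$. We can therefore perturb along one of them without leaving $\cX_0$.

\subsection{A hyperbolic closed geodesic}

Closed geodesics spiraling around a nondegenerate Reeb orbit were found in \cite{CdV22}. We need a hyperbolic one, connected to the tori.

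\begin{proposition}\label{prop:hyperbolic}
Let $g\in\cX_0$, let $\gamma$ be a closed Reeb orbit meeting $O'$, and let $U$ be a neighborhood of $\gamma$. After an arbitrarily small perturbation in $\cX_0$, there are a hyperbolic closed geodesic $\sigma$ with trace in $U$ and connections $\sigma\to T_a$ and $T_b\to\sigma$, with $a,b>c_1$.
\end{proposition}

\begin{proof}
Let $\ell$ be the period of $\gamma$. For $n$ large, set $\kappa=(n\pi/\ell)^{1/2}$. By \eqref{eq:limit}, $f^n$ converges near $\gamma\times\{1\}$ to $(q,r)\mapsto(\Phi_{\ell/r^2}(q),r)$. Write $q=(t,z)$ in tubular coordinates around $\gamma$. At the points of $\gamma\times\{1\}$, the derivative of $\Phi_{\ell/r^2}(q)-q$ with respect to $(z,r)$ is invertible, because $\gamma$ is hyperbolic. The implicit function theorem gives a closed curve $(q(t),r(t))$, $C^1$-close to $\gamma\times\{1\}$, and a function $e$ such that
\[
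f^n(q(t),r(t))=(q(t),r(t)+e(t)).
\]
By exactness, $\oint e(t)\,\eta(\dot q(t))\,dt=0$, where $\eta(\dot q)>0$. Thus $e$ has a zero with $e'\geq0$ and a zero with $e'\leq0$.

A zero of $e$ is a fixed point of $f^n$. Its multipliers are $\Lambda^{\pm1}$, close to those of $\gamma$, and $\mu^{\pm1}$, close to $1$. At this point,
\[
(2-\Lambda-\Lambda^{-1})(2-\mu-\mu^{-1})=\det(df^n-{\rm Id})
\]
is the product of $e'$ and a Jacobian in $(z,r)$ whose sign is constant along the curve. So we can choose the zero in such a way that $\mu+\mu^{-1}\geq2$. The corresponding closed geodesic $\sigma_n$ has its trace in $U$ and passes over $O'$. By Lemmas~\ref{lem:crossing} and~\ref{lem:control}, an arbitrarily small perturbation in $O'$ keeps it closed and makes $\mu+\mu^{-1}>2$. We take this perturbation so small that the convergence \eqref{eq:limit} is not affected.

Along a subsequence, the fixed points converge to some $(q_\infty,1)$ with $q_\infty\in\gamma$. Local strong unstable curves depend continuously on the map in $C^1$ \cite{HPS}. Those of our fixed points thus converge to $\omega\times\{1\}$, where $\omega$ is the local strong unstable curve of $q_\infty$ for the Reeb flow. A heteroclinic orbit from $\gamma$ to $\gamma_0$ meets $\omega$. Hence, for some $T$, the curve $\Phi_T(\omega)$ crosses $W^s_\loc(\gamma_0)$ transversally. By \eqref{eq:limit} and \eqref{eq:W}, for $n$ large, an iterate of the strong unstable curve of $\sigma_n$ meets $\cW^s$. This gives a geodesic from $\sigma=\sigma_n$ to a torus $T_a$, with $a\sim\ell_0\kappa$. In the same way, we get a geodesic from a torus $T_b$ to $\sigma$.

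Each of these two geodesics accumulates on $\sigma$, so it has a simple point in $O'$ which lies neither on the trace of $\sigma$ nor on the trace of the other one. We apply Lemma~\ref{lem:control} near these points, keeping the endpoints and changing the differential. This makes both intersections transverse.
\end{proof}

\subsection{A lemma on symplectic matrices}

We use coordinates $(x,\xi)\in\R^2\times\R^2$ and write symplectic matrices in blocks.

\begin{lemma}\label{lem:matrix}
For any $\delta>0$, there is $\eps>0$ with the following property. Let $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be symplectic, with $b$ invertible and $\|b^{-1}\|,\|b^{-1}a\|,\|db^{-1}\|<\eps$. Then $\mathsf KA$ is stable for some symplectic matrix $\mathsf K$ with $\|\mathsf K-{\rm Id}\|<\delta$.
\end{lemma}

\begin{proof}
Set $Z=b^{-1}$, $P_1=b^{-1}a$ and $P_2=db^{-1}$. After an arbitrarily small change of $A$, the symmetric part of $Z$ is invertible. After an orthogonal change of basis,
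\[
Z=\begin{pmatrix}z_1&\omega\\-\omega&z_2\end{pmatrix},\qquad z_1z_2\neq0 .
\]
For $S$ symmetric, let $L_S=\left(\begin{smallmatrix}{\rm Id}&0\\S&{\rm Id}\end{smallmatrix}\right)$. The matrices $P_1,P_2$ are symmetric, and $A=L_{P_2}A_0L_{P_1}$ with $A_0=\left(\begin{smallmatrix}0&b\\-Z^T&0\end{smallmatrix}\right)$. Take $\mathsf K=L_{S-P_1-P_2}$, with $S=\beta\,{\rm diag}(z_1,-z_2)$ and $1<\beta<3$. Then $\|\mathsf K-{\rm Id}\|\leq5\eps$, and $\mathsf KA$ is conjugate to $L_SA_0$. Its eigenvalues $\zeta$ are the roots of
\[
\det(S-\zeta Z-\zeta^{-1}Z^T)=(s^2-4)\det Z-(\beta^2-4)z_1z_2,\qquad s=\zeta+\zeta^{-1}.
\]
For $\beta$ close to $2$ and on the suitable side of it, this gives $s=\pm s_0$ with $0<s_0<2$. So $\mathsf KA$ has four distinct eigenvalues on the unit circle. Near such a matrix the two rotation angles vary freely, and a last arbitrarily small change of $\mathsf K$ removes the resonances.
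\end{proof}

\subsection{Closing the orbit}

We can now state the dynamical result on which the proof rests.

\begin{proposition}\label{prop:stable}
Let $g\in\cX_0$, let $\gamma$ be a closed Reeb orbit meeting $O'$, and let $\eps_0>0$. After an arbitrarily small perturbation in $\cX_0$, there is a stable closed geodesic $\varsigma$ whose trace meets $O'$ and such that
\[
\int_M\dist(\cdot,\gamma)\,dm_\varsigma<\eps_0 .
\]
\end{proposition}

\begin{proof}
We first apply Proposition~\ref{prop:hyperbolic} with $U=\{\dist(\cdot,\gamma)<\eps_0/2\}$. With Proposition~\ref{prop:chains}, we obtain chains
\begin{equation}\label{eq:chains}
\sigma\to T_a\to\dots\to T_{c_-},\qquad T_{c_+}\to\dots\to T_b\to\sigma .
\end{equation}
Let $\sigma_{**}$ be a geodesic from $T_{c_-}$ to $T_{c_+}$ with the tangency property, passing over $O'$. The union of $K$ and the traces of all the objects in \eqref{eq:chains} is compact. By Lemma~\ref{lem:crossing}, $\sigma_{**}$ has a simple point in $O'$ outside this union. Choose a short segment of $\sigma_{**}$, from $z_-$ to $z_+$, passing over this point. Choose a ball $B\Subset O'$ around the point, whose closure avoids the above union and the trace of the rest of $\sigma_{**}$.

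Take sections $\Pi_\pm$ through $z_\pm$, with Darboux coordinates $(x,\xi)$ centered at $z_\pm$ in which the transition map $\Pi_-\to\Pi_+$ is the identity. By the tangency property, we may assume that $\{\xi=0\}$ is the tangent plane at the origin to both $W^u(T_{c_-})\cap\Pi_-$ and $W^s(T_{c_+})\cap\Pi_+$. By Lemma~\ref{lem:control}, there is $\delta>0$ such that any triple $(z,z',\mathsf K)$ within $\delta$ of $(0,0,{\rm Id})$ is realized by a perturbation in $B$ of the prescribed small size. Let $\eps$ be given by Lemma~\ref{lem:matrix}.

Lemma~\ref{lem:inclination}, applied to \eqref{eq:chains}, provides points
\[
z'_-\in W^u(\sigma)\cap\Pi_-,\qquad z'_+\in W^s(\sigma)\cap\Pi_+
\]
within $\delta/2$ of the origin. At these points, the tangent planes $E^u$ and $E^s$ to the two surfaces are graphs over $\{\xi=0\}$ of slope less than $\eps/2$. Moreover, the traces of the backward orbit of $z'_-$ and of the forward orbit of $z'_+$ stay away from $\overline B$.

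These points are now fixed. Let $L_\pm\subset\Pi_\pm$ be the discs $\{x={\rm const}\}$ through $z'_\pm$. They are transverse to $W^s(\sigma)$ and $W^u(\sigma)$ respectively. By the inclination lemma for the hyperbolic orbit $\sigma$, there are geodesic segments from $z_{+,n}\in L_+$ to $z_{-,n}\in L_-$, with $z_{\pm,n}\to z'_\pm$, which follow the forward orbit of $z'_+$, turn $n$ times near $\sigma$, and follow the backward orbit of $z'_-$. They avoid $B$ and spend a bounded time outside $U$, while their length tends to infinity.

Let $A_n$ be the linearized transition map along the $n$-th segment, and let $L=\{x=0\}$. By the invariance of the hyperbolic cones near $\sigma$, we have $A_nL\to E^u$ and $A_n^{-1}L\to E^s$, and the smallest expansion factor of $A_n$ on $L$ tends to infinity. In block form, $A_nL$ is the graph of $db^{-1}$ and $A_n^{-1}L$ is the graph of $-b^{-1}a$. So, for $n$ large, $A_n$ satisfies the assumptions of Lemma~\ref{lem:matrix}, which gives a matrix $\mathsf K_n$.

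We perturb the metric in $B$ so that the transition map sends $z_{-,n}$ to $z_{+,n}$ with differential $\mathsf K_n$. The long segment is unchanged and closes up into a geodesic $\varsigma$, which passes through $B$ once. Its linearized Poincar\'e map $\mathsf K_nA_n$ is stable. For $n$ large, the proportion of time that it spends outside $U$ is as small as we wish.
\end{proof}

\section{Quantum limits}
\label{sect:eigen}

A \emph{microlocal quantum limit} is a probability measure $\beta$ on $S^*M$ such that, along a subsequence of an orthonormal eigenbasis, $\langle A\varphi_k,\varphi_k\rangle\to\int a\,d\beta$ for every classical pseudodifferential operator $A$ of order $0$ with principal symbol $a$. Any subsequence has a further subsequence with such a limit, and $\pr_*\beta$ is then the limit of $|\varphi_k|^2\nu$. We identify $S^*M$ with $\cE\sqcup S\Sigma$.

\begin{theorem}[{\cite[Theorem B]{CHT18}}]\label{thm:CHT}
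Any microlocal quantum limit is a sum $\beta_0+\beta_\infty$, where $\beta_0$ is carried by $\cE$ and is invariant by the geodesic flow, and $\beta_\infty$ is carried by $S\Sigma$ and is invariant by the lift of the Reeb flow.
\end{theorem}

We will use the following consequence of Fubini's theorem: a finite invariant measure gives zero mass to a Borel set that each orbit visits for a negligible set of times.

\subsection{From stable geodesics to eigenfunctions}

Let $\chi\in C^0(M)$ and $b\in\R$. The existence of an eigenvalue larger than a given number, all of whose normalized eigenfunctions satisfy $\int\chi|\varphi|^2d\nu>b$, is an open condition on $(g,b)$. Indeed, the forms $Q_g$ have a common domain, so the resolvent and the spectral projectors depend continuously on $g$ in norm.

\begin{proposition}\label{prop:modes}
Let $\varsigma$ be a stable closed geodesic of $g$, and let $B$ be a small ball around a simple point of its trace. There are metrics $g'$, arbitrarily close to $g$ and equal to $g$ outside $B$, having eigenspaces $\mathcal H_k$ with eigenvalues tending to infinity, such that
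\[
|\varphi_k|^2\nu\rightharpoonup m_{\varsigma(g')}
\]
for any choice of normalized $\varphi_k\in\mathcal H_k$. Here $\varsigma(g')$ is the continuation of $\varsigma$.
\end{proposition}

\begin{proof}
Let $\mathcal V$ be a small neighborhood of $g$ in the complete space of metrics equal to $g$ outside $B$. For $0\leq\chi\in C_c^\infty(B)$ and $k\geq1$, let $\mathcal V_{\chi,k}$ be the open set of those $g'\in\mathcal V$ having an eigenvalue larger than $k$ whose normalized eigenfunctions all satisfy
\begin{equation}\label{eq:lower}
\int\chi|\varphi|^2d\nu>\int\chi\,dm_{\varsigma(g')}-\frac1k .
\end{equation}

\emph{Step 1: $\mathcal V_{\chi,k}$ is dense.} Let $g'\in\mathcal V$, $a=\int\chi\,dm_{\varsigma(g')}$ and $\eps=1/(4k)$. Let $\mathsf S$ be a field of $g'$-orthogonal reflections on $B$ fixing the momentum of $\varsigma(g')$ along its trace, and set $g_s=g'_{s\chi\mathsf S}$. The length $\ell(s)$ of $\varsigma(g_s)$ satisfies $-2\dot\ell(0)/\ell(0)=a$. Let $E_n(s)$ be the quasi-eigenvalues given by Lemma~\ref{lem:beams}. For $s_0$ small, $n$ large and $s\in[0,s_0]$, we have
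\[
\dot E_n/E_n>a-\eps,\qquad\int\chi\,dm_{\varsigma(g_s)}<a+\eps .
\]

The forms $Q_{g_s}$ depend analytically on $s$. By \cite[Chapter VII, \S4]{Kato}, the ordered eigenvalues $\lambda_j(s)$ are continuous and piecewise analytic. Outside a countable set of values of $s$, we have $\dot\lambda_j=\dot Q_{g_s}(\varphi)$ for \emph{every} normalized eigenfunction $\varphi$ associated with $\lambda_j(s)$. As $\mathsf S$ has eigenvalues $\pm1$, an integration by parts gives
\begin{equation}\label{eq:speed}
\dot\lambda_j\leq\int\chi\,g_s^*(d\varphi,d\bar\varphi)\,d\nu\leq\lambda_j\int\chi|\varphi|^2d\nu+C_\chi .
\end{equation}

Set $u_j=\log(\lambda_j/E_n)$. By Lemma~\ref{lem:beams}, the sets $I_j=\{s:|u_j(s)|<\delta_n\}$ cover $[0,s_0]$, with $\delta_n=Cn^{-5}$. The number of eigenvalues below $\lambda$ is $O(\lambda^2)$ \cite{Met}, uniformly in $s$ by the min-max principle. So only $O(n^4)$ of these sets are nonempty. Suppose that $\dot u_j\leq-\eps$ almost everywhere on $I_j$, for every $j$. The truncation of $u_j$ to $[-\delta_n,\delta_n]$ is then nonincreasing, and $|I_j|\leq2\delta_n/\eps$. This gives $s_0=O(n^{-1})$, which is false for $n$ large.

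Hence there are $j$ and a non-exceptional $s\in I_j$ with $\dot\lambda_j/\lambda_j>a-2\eps$. For $n$ large, \eqref{eq:speed} gives $\int\chi|\varphi|^2d\nu>a-3\eps$ for all normalized $\varphi$ in the eigenspace. Thus $g_s\in\mathcal V_{\chi,k}$. As $s_0$ is arbitrarily small, the density follows.

\emph{Step 2: identification of the limit.} We let $\chi$ run over a countable set which is uniformly dense among the nonnegative functions of $C_c^\infty(B)$. By Baire's theorem, a dense set of $g'\in\mathcal V$ belongs to $\mathcal V_{\chi,k}$ for all $\chi$ and $k$. Fix such a $g'$ and write $\varsigma=\varsigma(g')$.

Let $\alpha\subset B$ be a short compact arc of the trace of $\varsigma$, and let $\chi_k\in C_c^\infty(B)$ decrease to ${\bf 1}_\alpha$. Let $\mathcal H_k$ be eigenspaces, with distinct eigenvalues, satisfying \eqref{eq:lower} for $\chi_k$. Any microlocal quantum limit $\beta=\beta_0+\beta_\infty$ of normalized functions $\varphi_k\in\mathcal H_k$ satisfies
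\[
\pr_*\beta(\alpha)\geq m_\varsigma(\alpha)>0 .
\]
The arc $\alpha$ is transverse to the Reeb flow, so $\pr_*\beta_\infty(\alpha)=0$. By Lemma~\ref{lem:crossing}, the geodesics other than $\varsigma$ and $\bar\varsigma$ lie over $\alpha$ at countably many times, so they do not contribute either. Therefore $\pr_*\beta(\alpha)=\beta_0(\varsigma\cup\bar\varsigma)\,m_\varsigma(\alpha)$. This forces $\beta_0(\varsigma\cup\bar\varsigma)=1$, and $\pr_*\beta=m_\varsigma$ by invariance.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

Let $\gamma$ be a closed Reeb orbit meeting $O'$ and let $k\geq1$. Consider the set $\cX_{\gamma,k}$ of metrics in $\cX$ having an eigenvalue larger than $k$ whose normalized eigenfunctions all satisfy
\[
\int_M\dist(\cdot,\gamma)\,|\varphi|^2\,d\nu<\frac1k .
\]
This set is open in $\cX$. It is also dense: starting from a metric in $\cX_0$, we apply Proposition~\ref{prop:stable} with $\eps_0=1/k$, and then Proposition~\ref{prop:modes} with a ball $B\Subset O'$. There are countably many closed orbits. By Baire's theorem, we can choose $g$ in all the sets $\cX_{\gamma,k}$ and arbitrarily close to $g_2$. This metric equals $g_0$ outside $O$ and is as close to $g_0$ in $C^1$ as we wish.

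Let $(\varphi_k)_{k\in\N}$ be any orthonormal eigenbasis of $-\Delta_g$. It contains an element of each eigenspace. So, for each $\gamma$ meeting $O'$, it has a microlocal quantum limit $\beta^\gamma$ whose projection is carried by $\gamma$. Geodesics are horizontal and $\gamma$ is transverse to $\cD$, so each geodesic lies over $\gamma$ at a discrete set of times. By Theorem~\ref{thm:CHT}, $\beta^\gamma$ is carried by $S\Sigma$ and $\pr_*\beta^\gamma=m_\gamma$.

By a theorem of Sigmund \cite{Sig}, the measures on closed orbits of a transitive Anosov flow are weakly dense among its invariant probability measures. Let $m$ be invariant and $\eps\in(0,1)$. A periodic measure close enough to $(1-\eps)m+\eps\nu$ gives positive mass to the open set $O'$. Thus $m$ is a limit of measures $m_{\gamma_j}$ with $\gamma_j$ meeting $O'$.

The set of microlocal quantum limits of our basis is weakly compact. Any limit point of the $\beta^{\gamma_j}$ is therefore a microlocal quantum limit, carried by $S\Sigma$, which projects to $m$. This proves Theorem~\ref{thm:local} and the microlocal statement of Remark~\ref{rem:microlocal}. With Lemma~\ref{lem:symmetric}, it also proves Theorem~\ref{thm:main}. \qed

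\appendix

\section{Gaussian beams}
\label{sect:beams}

We recall the construction of quasimodes along a stable orbit \cite{Ral}, in order to check that it does not use ellipticity and that it is smooth in a parameter.

\begin{lemma}\label{lem:beams}
Let $(g_s)$ be a smooth family of associated metrics with stable closed geodesics $\varsigma_s$, depending smoothly on $s$, of length $\ell(s)$. For $s$ in a small interval and $n$ large, there are smooth real functions $E_n$ such that
\[
E_n(s)=\Big(\frac{2\pi n}{\ell(s)}\Big)^2+O_{C^1}(n),\qquad\dist\big(E_n(s),{\rm Spec}(-\Delta_{g_s})\big)=O(n^{-3}),
\]
uniformly in $s$.
\end{lemma}

\begin{proof}
All the objects below depend smoothly on $s$, which we omit. Take coordinates $(t,y)\in\R/\ell\Z\times\R^2$ on an immersed tube around the trace $\{y=0\}$, such that $\varsigma(t)=dt$. After conjugation by the square root of the density, the operator is $P=\sum D_iG^{ij}D_j+V$, where $D=-i\partial$, $G$ is the matrix of $g^*$ and $V$ is real. Hamilton's equations give $G^{tt}=1$, $G^{ty}=0$ and $\partial_yG^{tt}=0$ on $\{y=0\}$. With $k=2\pi n/\ell$ and $Y=k^{1/2}y$, Taylor's formula yields
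\[
e^{-ikt}Pe^{ikt}\sim k^2+k\Big(L_0+\sum_{j\geq1}k^{-j/2}L_j\Big),\qquad L_0=2D_t+H_t .
\]
Here $H_t$ is the Weyl quantization of a real quadratic form in $(Y,D_Y)$, and $\frac12H_t$ generates the linearized Poincar\'e flow. The operator $L_j$ is polynomial in $(Y,D_Y,D_t)$, with coefficients smooth in $t$, of degree at most $j+2$ when $D_t$ is given degree two.

The Poincar\'e map has simple eigenvalues on the unit circle. By Floquet theory and the metaplectic representation, there are a Gaussian $v_0(t,Y)$ and two creation operators $C_1(t),C_2(t)$, linear in $(Y,D_Y)$, all $\ell$-periodic, such that
\[
L_0v_0=\mu_0v_0,\qquad[L_0,C_i]=\frac{2\theta_i}{\ell}\,C_i ,
\]
for a suitable choice of the signs of the rotation angles $\theta_i$. Let $\mathcal S_d$ be the space of products of $v_0$ by polynomials of degree at most $d$ in $Y$ with smooth periodic coefficients. It is the direct sum of the spaces $C^\infty(\R/\ell\Z)\,C^\alpha v_0$, $|\alpha|\leq d$, on which $L_0-\mu_0$ acts as $2(D_t+\alpha\cdot\theta/\ell)$. By stability, for $d\leq21$, its range is the orthogonal complement of $v_0$ in $\mathcal S_d$.

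As $L_j\mathcal S_d\subset\mathcal S_{d+3j}$, we can solve successively
\[
(L_0-\mu_0)v_j=-\sum_{i=1}^j(L_i-\mu_i)v_{j-i},\qquad v_j\in\mathcal S_{3j},\quad1\leq j\leq7,
\]
choosing $\mu_j$ so that the right-hand side is orthogonal to $v_0$. Set
\[
u=e^{ikt}\sum_{j=0}^7k^{-j/2}v_j,\qquad E=k^2+k\sum_{j=0}^7k^{-j/2}\mu_j ,
\]
and cut $u$ off at a fixed small distance from $\{y=0\}$. Then $\|(P-E)u\|=O(k^{-3})\|u\|$ on the tube.

We push $u$ forward to $M$ by summing over the sheets of the immersion. The error keeps the same bound. The norm stays comparable to $\|u\|$, because the trace contains an arc of simple points. Since $-\Delta_g$ is self-adjoint, $E_n={\rm Re}\,E$ has the required properties.
\end{proof}

\begin{thebibliography}{FNDB}
\bibitem[Has]{Has} A. Hassell, Ergodic billiards that are not quantum unique ergodic, with an appendix by the author and L. Hillairet, \emph{Ann. of Math.} 171 (2010).
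\end{thebibliography}

\end{document}
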